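# STEIN MANIFOLDS AS RIEMANN DOMAINS OVER A FIXED RATIONAL VARIETY

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *Riemann domain* over a complex manifold $Y$ is a complex manifold $X$ with a locally biholomorphic map $X\to Y$. We call such maps *étale*. Stein manifolds were introduced as an abstract form of the domains of holomorphy spread over $\mathbb C^n$, and one may ask how much the abstraction added. In dimension one it added nothing: by Gunning and Narasimhan [GN], every open Riemann surface is a Riemann domain over $\mathbb C$.

In higher dimension, a Riemann domain over $\mathbb C^n$ must have trivial tangent bundle. Forstnerič [F1] proved the homotopy principle for submersions of $n$-dimensional Stein manifolds to $\mathbb C^q$ with $q<n$. He left open the old question whether every parallelizable Stein manifold is a Riemann domain over $\mathbb C^n$. This has recently been answered affirmatively in [Eq].

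We treat Stein manifolds with arbitrary tangent bundle. All of them are Riemann domains, once $\mathbb C^n$ is replaced by a single birational model.

**THEOREM I.** *For every $n\ge1$ there is a smooth projective variety $Y_n$, with a birational morphism $Y_n\to\mathbb P^n$, such that every Stein manifold of dimension $n$ is a Riemann domain over $Y_n$.*

The variety depends only on $n$, and there is no hypothesis on the Stein manifold. In particular its topology may be infinite. It follows that every connected Stein manifold is the complete analytic continuation, over $Y_n$, of one function germ (Corollary 2.4).

Two older results are close to Theorem I. Grauert [Gra] represented every Stein manifold as a *ramified* domain over $\mathbb C^n$. Stout [St] showed that every *relatively compact* domain in a Stein manifold is an open subset of an affine algebraic manifold, which depends on the domain (see also [DLS]). Theorem I is unramified and global, and its target is fixed and rational. It does not give an injective map, and it cannot: the intersection forms of the open subsets of one compact manifold have bounded rank.

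The main new point is the following property of $Y_n$.

**THEOREM II.** *Every complex vector bundle of rank $n$ over a CW complex of dimension at most $n$ is a pull-back of the tangent bundle of $Y_n$.*

For $n\ge 8$, no variety obtained from $\mathbb P^n$ by blowing up smooth centres satisfies either theorem (Proposition 2.6). Our centre has self-intersections whose branches are permuted by monodromy. The proof combines Segal's splitting of $\Omega^\infty\Sigma^\infty\mathbb P^\infty$ [Se1] with the Lefschetz theorem of Goresky and MacPherson [GM].

To pass from Theorem II to Theorem I we need a Runge theorem for étale maps to $Y_n$. Its proof follows a scheme introduced for holomorphic maps by OpenAI [OA] and developed by An, Du, Guo, Wang and Xie [ADGWX]. That scheme consists of polynomial source coordinates with thin boundary fibres, extension in one variable, passage across an analytic subset, and removal of real faces. We carry it out for étale maps, patching by the splitting lemma of [F1]. With target $\mathbb C^n$ this recovers the theorem of [Eq] quoted above, for which we claim no novelty.

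Our construction gives no bound on the complexity of $Y_n$ and leaves two questions open.

*Problem 1.* What is the simplest possible $Y_n$ for $n\ge4$?

*Problem 2.* Is there an affine variety with the property in Theorem I?

## 2. The main results

For $n=1$ we take $Y_1=\mathbb P^1$ and use [GN]. From now on $n\ge2$.

*1. A universal tangent bundle.* The variety $Y_n$ will be a compactification of the following one.

**THEOREM 2.1.** *There are a smooth connected quasi-projective variety $Y^0$ of dimension $n$ and a morphism $\beta:Y^0\to\mathbb C^n$ such that:*

*(a) $\beta$ is an isomorphism over the complement of an algebraic subvariety $Z$ of codimension at least two;*

*(b) every complex vector bundle of rank $n$ over a CW complex of dimension at most $n$ is the pull-back of $TY^0$ by a continuous map.*

*2. The homotopy principle.* An étale map defined on all of $\mathbb C^n$ is called *entire*. An $n$-dimensional complex manifold $Y$ is called *covered* if each of its points lies in the image of an entire étale map to $Y$.

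**THEOREM 2.2.** *Let $Y$ be a complex manifold of dimension $n$. Suppose that $Y\setminus E$ is covered for some closed nowhere dense analytic subset $E$. Then every étale map to $Y$ from a neighbourhood of a compact convex set $K\subset\mathbb C^n$ is a uniform limit on $K$ of entire étale maps.*

**COROLLARY 2.3.** *Suppose that $Y\setminus E\cong\mathbb C^n\setminus Z$, with $E$ as above and $Z$ algebraic of codimension at least two. A continuous map $f:X\to Y$ from an $n$-dimensional Stein manifold is homotopic to an étale map if and only if $f^*TY\cong TX$.*

*3. Analytic continuation and algebraic atlases.* Theorem I has the following consequences.

**COROLLARY 2.4.** *Every connected Stein manifold of dimension $n$ is biholomorphic to a connected component of the étalé space of the sheaf $\mathcal O_{Y_n}$.*

**COROLLARY 2.5.** *There are finitely many $n$-dimensional algebraic subvarieties of $\mathbb C^n\times\mathbb C^n$ with the following property. Every Stein manifold of dimension $n$ has an atlas in which the graph of each transition map lies in one of them.*

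*4. Examples.* For $n=2,3$ one may take $Y^0=\mathrm{Bl}_0\mathbb C^2\times\mathbb C^{n-2}$. Indeed, over a complex of dimension at most three a bundle is determined by its rank and $c_1$, every class in $H^2$ is induced from $\mathbb P^1$, and $c_1(Y^0)$ has degree one on the exceptional curve. In large dimensions nothing so simple works.

**PROPOSITION 2.6.** *For $n\ge8$ there is an $n$-dimensional Stein manifold which is not a Riemann domain over any variety obtained from $\mathbb P^n$ by successive blow-ups along smooth centres.*

*Proof.* Let $X$ be the product of $\mathbb C^{n-8}$ with a Grauert tube around the quaternionic projective plane. Then $H^2(X;\mathbb Z)=0$, the group $H^4(X;\mathbb Z)$ is generated by a class $u$ with $u^2$ of infinite order, and $c_2(TX)=-p_1(\mathbb{HP}^2)=\pm2u$.

Let $\pi:Y'\to Y$ be a blow-up with smooth exceptional divisor $j:E\hookrightarrow Y'$. The class $c_2(Y')-\pi^*c_2(Y)$ vanishes off $E$, so it equals $j_*a$ for some $a\in H^2(E;\mathbb Z)$. Its square is $[E]\cup j_*(a^2)$. For any map $f:X\to Y'$ we have $f^*[E]=0$. Hence $(f^*j_*a)^2=0$, and so $f^*j_*a=0$.

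The class $c_2(\mathbb P^n)$ also pulls back to zero. By induction, so does $c_2$ of every iterated blow-up. An étale map would pull it back to $c_2(TX)\ne0$. ∎

*5. Outline of the proofs.* Theorem 2.2 is proved for polydiscs in Sect. 3 and for convex sets in Sect. 4. Section 5, which is independent of these, proves Theorem 2.1. The remaining statements are deduced in Sect. 6.

## 3. Approximation of étale maps on polydiscs

Fix a complete Riemannian distance on $Y$. Let $\Delta$ be the unit disc and $\mathbb T^n=(\partial\Delta)^n$. We shall use the following remark.

(∗) Let $u(Q,\zeta)$ be holomorphic on a product $P\times D$ of convex domains, with $D\subset\mathbb C$ and $\partial_\zeta u\neq0$. Then $u$ is a locally uniform limit of entire functions whose $\zeta$-derivative has no zeros.

To see this, fix $a\in D$, approximate $u(\cdot,a)$ and $\log\partial_\zeta u$ by polynomials, and integrate.

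A *Cartan pair* is a pair of compact sets $A,B$ such that $A\cup B$ has a basis of Stein neighbourhoods and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$.

**LEMMA 3.1.** *Let $(A,B)$ be a Cartan pair in $\mathbb C^n$. Let $U_A\supset A$, $U_B\supset B$ and $V\supset A\cap B$ be open sets with $V\subset U_A\cap U_B$. There are open sets $A'\supset A$ and $B'\supset B$, depending only on these data, with the following property.*

*If $f:U_A\to Y$ and $g_\nu:U_B\to Y$ are étale and $g_\nu\to f$ locally uniformly on $V$, then for large $\nu$ there are étale maps $f_\nu:A'\cup B'\to Y$ such that $f_\nu\to f$ uniformly on $A'$ and $f_\nu(B')\subset g_\nu(U_B)$.*

*Proof.* By the inverse function theorem, $f=g_\nu\circ\gamma_\nu$ on a fixed neighbourhood of $A\cap B$, with $\gamma_\nu$ injective and tending to the identity. By the splitting lemma [F1, Theorem 4.1], $\gamma_\nu=\beta_\nu\circ\alpha_\nu^{-1}$ near $A\cap B$. Here $\alpha_\nu$ and $\beta_\nu$ are injective holomorphic maps tending to the identity on fixed neighbourhoods of $A$ and $B$. For sufficiently small fixed $A'$ and $B'$, the maps $f\circ\alpha_\nu$ and $g_\nu\circ\beta_\nu$ agree on $A'\cap B'$ and define $f_\nu$. ∎

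**LEMMA 3.2.** *Let $Y'\subset Y$ be a covered open subset. Let $f$ be an étale map to $Y$ defined near $\overline\Delta^n$, with $f(\mathbb T^n)\subset Y'$, and let $0<r<1$. Then $f$ can be approximated uniformly on $(r\overline\Delta)^n$ by étale maps which are defined near $(r\overline\Delta)^{n-1}\times4\overline\Delta$ and send $(r\overline\Delta)^{n-1}\times\partial(4\Delta)$ into $Y'$.*

*Proof.* Near a point of $\mathbb T^n$ we have $f=e\circ\varphi$, where $e:\mathbb C^n\to Y'$ is étale and $\varphi$ maps a small ball biholomorphically onto a convex domain. By Andersén and Lempert [AL], $\varphi$ is a locally uniform limit of automorphisms of $\mathbb C^n$. Hence $\mathbb T^n$ is covered by finitely many open balls $\Omega_i$ such that $f(\Omega_i)\subset Y'$ and $f|_{\Omega_i}$ is a locally uniform limit of entire étale maps to $Y'$.

*Step 1: coordinates with thin fibres.* Choose $r<r_1<r_2<\rho<1$, and put $P_1=(r_1\Delta)^{n-1}$ and $P=(r_2\Delta)^{n-1}$. For a large integer $N$, define an automorphism $\Psi(Q,t)=(z_1,\dots,z_n)$ of $\mathbb C^n$ by
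$$z_n=t,\qquad z_j=Q_j+z_{j+1}^N\quad(1\le j<n).$$
We regard the $z_j$ as functions of $(Q,t)$. The function $z_1$ is a monic polynomial of degree $M=N^{n-1}$ in $t$.

As $N\to\infty$, $\Psi$ tends to the identity uniformly on $(r\overline\Delta)^n$. It therefore suffices to approximate $f\circ\Psi$ for one large $N$.

If $Q\in\overline P$ and $|z_1|\le1$, then induction gives $|z_j|\le3^{1/N}$ for all $j$. So for large $N$ the map $f\circ\Psi$ is étale near $\{Q\in\overline P,\ |z_1|\le1\}$.

If $Q\in\overline P$ and $|z_1|>\rho$, then $|z_2|^N>\rho-r_2$. For large $N$ this gives $|z_2|>\rho$, and inductively $|z_j|>\rho$ for all $j$. On this set define, using the principal logarithm,
$$\varepsilon_1=0,\qquad \varepsilon_{j+1}=\frac{\varepsilon_j+\operatorname{Log}(1-Q_j/z_j)}{N},\qquad \zeta=te^{-\varepsilon_n}.$$
Since $z_{j+1}^N=z_j(1-Q_j/z_j)$, downward induction gives
$$z_j=\zeta^{N^{n-j}}e^{\varepsilon_j},\qquad |\varepsilon_j|\le \frac{2}{N}\,\bigl|\log(1-r_2/\rho)\bigr|. \tag{3.1}$$

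In particular $z_1=\zeta^M$. For fixed $Q$, the function $z_1$ is a proper map of degree $M$ onto $\{|z_1|>\rho\}$, so $\zeta$ is a proper map of degree one. Thus $(Q,\zeta)$ are coordinates identifying $\{Q\in P,\ |z_1|>\rho\}$ with $P\times\{|\zeta|^M>\rho\}$. Let $F(Q,\zeta)$ denote $f\circ\Psi$ in these coordinates.

Let $|a|=1$. By (3.1), $\Psi$ maps the whole fibre $\{Q\in\overline P,\ \zeta=a\}$ to within $O(1/N)$ of the point $(a^M,\dots,a^N,a)\in\mathbb T^n$, uniformly in $a$. Fix $N$ so large that each of these fibres is mapped into one of the balls $\Omega_i$.

Then $a$ is the centre of a disc $D$ such that $\Psi$ maps $P\times D$ into $\Omega_i$. Apply (∗) to $t$ as a function of $(Q,\zeta)$. We conclude that $F$ maps $P\times D$ to $Y'$ and is there a locally uniform limit of entire étale maps to $Y'$.

*Step 2: extension in $\zeta$.* Choose points $a_1,\dots,a_m$ in cyclic order on the unit circle so that the closed arc from $a_k$ to $a_{k+1}$ lies in one of these discs, say $D_k$. Choose $\eta>0$ such that $(1-3\eta)^M>\rho$ and the annulus $\{1-3\eta\le|\zeta|\le1\}$ lies in $\bigcup D_k$.

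Let $\Sigma$ be the union of this annulus with the radial segments $\sigma_k=[a_k,12a_k]$, and put $\mathcal R=\{1-3\eta\le|\zeta|\le12\}$. Let $\Gamma_k$ be the union of $\sigma_k$, $\sigma_{k+1}$ and the arc between them.

There is an entire function $\chi$ without critical points, as close to the identity on $\overline\Delta$ as we wish, with $\chi(\Gamma_k)\subset D_k$ for all $k$. To construct it, take a continuous function on $\overline\Delta\cup\bigcup\sigma_k$ which vanishes on $\overline\Delta$ and decreases quickly to a very negative value along each segment. Approximate it by a polynomial $h$, using Mergelyan's theorem, and set $\chi(\zeta)=\int_0^\zeta e^{h}$.

The map $F_\chi(Q,\zeta)=F(Q,\chi(\zeta))$ is étale near $\overline P_1\times\Sigma$, with values in $Y'$. For small $\epsilon>0$ consider the Cartan pair
$$A=\overline P_1\times\{\zeta\in\mathcal R:\operatorname{dist}(\zeta,\Sigma)\le2\epsilon\},\qquad B=\overline P_1\times\{\zeta\in\mathcal R:\operatorname{dist}(\zeta,\Sigma)\ge\epsilon\}.$$
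The set $B$ is a disjoint union of compact pieces $B_k$, one in each sector between consecutive segments. For small $\epsilon$, the map $\mathrm{id}\times\chi$ sends $A\cap B_k$ into $P\times D_k$.

Near $B_k$ take the maps $e_\nu\circ(\mathrm{id}\times\chi)$, where the $e_\nu$ are entire étale maps to $Y'$ converging to $F$ on $P\times D_k$. Lemma 3.1, with target $Y'$, gives étale maps near $\overline P_1\times\mathcal R$ which approximate $F_\chi$ on $A$.

Now let $\chi$ tend to the identity on $\overline\Delta$. We obtain étale maps
$$G_\nu:P_1\times\{1-3\eta<|\zeta|<12\}\to Y'$$
which converge to $F$ locally uniformly on $P_1\times\{1-3\eta<|\zeta|<1\}$.

*Step 3: patching.* In the $(Q,t)$-space consider
$$A=\{Q\in(r\overline\Delta)^{n-1},\ |z_1|\le(1-\eta)^M\},\qquad B=\{Q\in(r\overline\Delta)^{n-1},\ 1-2\eta\le|\zeta|\le8\}.$$
Their union is the polynomial polyhedron $\{Q\in(r\overline\Delta)^{n-1},\ |z_1|\le8^M\}$, and $(A,B)$ is a Cartan pair. Since $N$ is large, $A$ contains $(r\overline\Delta)^n$. By (3.1), $A\cup B$ contains $(r\overline\Delta)^{n-1}\times4\overline\Delta$, and the points of this polydisc with $|t|=4$ lie in $B$. Lemma 3.1, applied to $f\circ\Psi$ and the maps $G_\nu$, completes the proof. ∎

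**PROPOSITION 3.3.** *With $Y'$ and $f$ as in Lemma 3.2, $f$ is a locally uniform limit on $\Delta^n$ of entire étale maps to $Y$.*

*Proof.* The map furnished by Lemma 3.2 sends the distinguished boundary of the new polydisc into $Y'$. So we may rescale, permute the coordinates, and apply the lemma again.

We extend in the $n$ coordinates cyclically, using factors $r=r^{(\nu)}$ whose product is as close to $1$ as we wish. All the radii then tend to infinity. If the errors are summable and small enough, the maps converge locally uniformly on $\mathbb C^n$ to a map which is close to $f$ on a given compact subset of $\Delta^n$. The limit has nonzero Jacobian at the origin, so it is étale by Hurwitz's theorem. ∎

**COROLLARY 3.4.** *Under the hypothesis of Theorem 2.2, $Y$ is covered.*

*Proof.* Let $y\in Y$. Choose local coordinates centred at $y$ such that a small circle around the origin in the last coordinate axis misses $E$. Taking the other radii very small, we get a coordinate polydisc centred at $y$ whose distinguished boundary misses $E$. Apply Proposition 3.3 to its parametrization, with $Y'=Y\setminus E$. A sufficiently good approximation has $y$ in its image. ∎

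## 4. Approximation on convex sets

In this section $Y$ is covered. Call a compact set $S\subset\mathbb C^n$ *admissible* if every neighbourhood $U$ of $S$ contains a neighbourhood $V$ of $S$ such that each étale map $U\to Y$ is a uniform limit on $V$ of entire étale maps. Automorphisms of $\mathbb C^n$ preserve admissibility.

A product of $n$ compact convex subsets of $\mathbb C$ is admissible. Indeed, it has a basis of neighbourhoods which are products of convex planar domains. Riemann maps identify such a neighbourhood with $\Delta^n$, and by (∗) they are limits of entire functions without critical points. Now apply Proposition 3.3 with $Y'=Y$.

We use Lemma 3.1 in the following form.

(∗∗) Let $(A,B)$ be a Cartan pair and $U$ a neighbourhood of $A$. Suppose that $B$ is a disjoint union of finitely many compact sets $B_k$. Suppose also that each $A\cap B_k$ has a neighbourhood on which every étale map $U\to Y$ is a uniform limit of entire ones. Then there are neighbourhoods $A'$ of $A$ and $U'$ of $A\cup B$ such that every étale map $U\to Y$ is a uniform limit on $A'$ of étale maps $U'\to Y$.

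The second assumption holds if each $A\cap B_k$ lies in an admissible subset of $U$.

**PROPOSITION 4.1.** *Let $1\le m\le n$. If $K\subset\mathbb C^m$ is compact and convex, and $P$ is a product of $n-m$ compact convex subsets of $\mathbb C$, then $K\times P$ is admissible.*

*Proof.* The case $m=1$ was just proved. Let $m\geq2$ and assume the statement for $m-1$. All the sets below are to be multiplied by $P$, which we omit from the notation.

*Step 1: a compact convex set $S\subset\mathbb C^{m-1}\times\mathbb R$ is admissible.* Write points as $(z,s)$, and write $T(s)\subset\mathbb C^{m-1}$ for the slices of a set $T$. A compact set in $\mathbb C^{m-1}\times\mathbb R$ with convex slices is polynomially convex, and so has a basis of Stein neighbourhoods.

Fix a neighbourhood $U$ of $S$, and let $I$ be the projection of $S$ to $\mathbb R$. If $I$ is a point, the induction hypothesis applies. Otherwise divide $I$ by points $s_1,\dots,s_{k-1}$ into short closed intervals $I_1,\dots,I_k$, with $k\ge2$.

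Let $K_j$ be a small closed convex neighbourhood of the projection to $\mathbb C^{m-1}$ of $S\cap\{s\in I_j\}$. We may assume that $K_j\times I_j\subset U$. These products are admissible by the induction hypothesis.

Put $L_j=K_j\cap K_{j+1}$, a convex neighbourhood of $S(s_j)$, and choose $c_j$ in its interior. Choose $\eta>0$, less than a tenth of the length of each $I_j$, such that $S(s)\subset L_j$ for $|s-s_j|\le5\eta$. Let $\delta(s)=\min_j|s-s_j|$. In the formulas below, $j$ is the index at which this minimum is attained.

Choose a closed polydisc $W$ containing all the $K_j$. Then choose $\Lambda\ge1$ with $W\subset c_j+\Lambda(L_j-c_j)$ for all $j$, and a closed polydisc $W'$ containing all these dilates. Define compact sets over $I$ by their slices:
$$A_0(s)=\begin{cases}L_j,&\delta\le2\eta,\\ S(s),&\delta>2\eta,\end{cases}\qquad T(s)=\begin{cases}L_j,&\delta<3\eta,\\ W',&\delta\ge3\eta,\end{cases}\qquad A_1(s)=\begin{cases}S(s),&\delta<4\eta,\\ W,&\delta\ge4\eta.\end{cases}$$

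First put $B_0=T\cap\{\delta\ge\eta\}$. Then $(A_0,B_0)$ is a Cartan pair with union $T$, and $S\subset A_0\subset U$. The part of $A_0\cap B_0$ over $I_j$ lies in $K_j\times I_j$. By (∗∗), étale maps on $U$ are limits near $A_0$ of étale maps on a fixed neighbourhood of $T$.

Next put $B_1=W\times\{s\in I:\delta(s)\le5\eta\}$. Then $(A_1,B_1)$ is a Cartan pair with union $W\times I$, and $S\subset A_1\subset T$. The part of $A_1\cap B_1$ near $s_j$ lies in
$$\Pi_j=\{(z,s):|s-s_j|\le5\eta,\ z\in c_j+\lambda(s)(L_j-c_j)\}\subset T.$$
Here $\lambda$ is continuous with values in $[1,\Lambda]$, equal to $1$ for $|s-s_j|\le3\eta$ and to $\Lambda$ for $|s-s_j|\ge4\eta$.

The set $\Pi_j$ is admissible. Indeed, any neighbourhood of it contains the corresponding set with $\lambda$ replaced by $e^h\ge\lambda$, for a suitable real polynomial $h$. This larger set is the image of $L_j\times[s_j-5\eta,s_j+5\eta]$ under the automorphism $(z,w)\mapsto(c_j+e^{h(w)}(z-c_j),w)$, and the induction hypothesis applies.

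A second use of (∗∗) therefore takes us from a neighbourhood of $T$ to a fixed neighbourhood of $W\times I$, with approximation near $A_1$. Finally, $W\times I$ is admissible. All three approximations hold on neighbourhoods of $S$ which depend only on $U$. Hence $S$ is admissible.

*Step 2: removal of faces.* Let $U$ be a neighbourhood of $K$. Choose a compact polytope $K_0$ with $K\subset K_0\subset U$. There is a chain of polytopes $K_0\subset K_1\subset\dots\subset K_l$, ending in a cube, such that $K_{i-1}=K_i\cap\{\ell_i\le0\}$ for real affine functions $\ell_i$. We may assume that the inclusions are strict.

The face $K_i\cap\{\ell_i=0\}$ is admissible, by Step 1 and a complex affine change of coordinates. Given a neighbourhood of $K_{i-1}$, the hypothesis of (∗∗) therefore holds for
$$A=K_{i-1},\qquad B=K_i\cap\{\ell_i\ge-\eta\},$$
provided that $\eta>0$ is small enough. After $l$ applications of (∗∗) we reach the cube, which is admissible. ∎

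*Proof of Theorem 2.2.* Combine Corollary 3.4 with the case $m=n$ of Proposition 4.1. ∎

## 5. A variety with a universal tangent bundle

Let $K$ be the $n$-skeleton of $BU(n)$ in its Schubert decomposition, and let $\xi$ be the universal bundle on $K$. Then $K$ is a finite connected complex, and every bundle of rank $n$ over a complex of dimension at most $n$ is induced from $\xi$. It suffices to realize $\xi$.

We first construct a variety $\mathcal B$ of large dimension, birational to an affine space, whose tangent bundle induces $\xi$ stably. We then cut it down to dimension $n$.

*1. Sums of line bundles with monodromy.* Let $H$ be the hyperplane bundle on $\mathbb P^r$. Fix a base point $*$ and an identification $H_*=\mathbb C$.

**LEMMA 5.1.** *For some $m$ and $r$ there are a subspace $\widetilde K\subset K\times\mathbb C^m$, a compact set $C\subset\widetilde K$ and a continuous map $\lambda:\widetilde K\to\mathbb P^r$ with the following properties. The projection $\widetilde K\to K$ is a local homeomorphism, $\lambda=*$ outside the interior of $C$, and*
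$$[\xi]-n=\Bigl[\ \bigoplus_{z\in C_p}(H_{\lambda(p,z)}-\mathbb C)\ \Bigr]_{p\in K}\qquad\text{in }K^0(K), \tag{5.1}$$
*where $C_p=\{z:(p,z)\in C\}$.*

The right side is the Whitney sum over the sheets. A sheet can enter or leave $C$ only where its contribution is zero. Concretely, suppose that lines indexed by $z\in C_p$ are split off, continuously along the sheets, from a trivial bundle $R$. Replacing each of them by $H_{\lambda(p,z)}$ gives a vector bundle $R^\lambda$, and the right side of (5.1) is $[R^\lambda]-[R]$.

*Proof.* Let $\mathcal C$ be the space of finite subsets of $\mathbb C^\infty$ with labels in $\mathbb P^\infty$, in which a point disappears when its label is $*$. It is weakly equivalent to $\Omega^\infty\Sigma^\infty\mathbb P^\infty$ ([Ma], [Se2]). The infinite loop map $\mathcal C\to BU$ extending $\mathbb P^\infty\to BU$ sends a configuration to the Whitney sum of the virtual lines $H-\mathbb C$ at its labels. Segal's theorem [Se1] says that every map $K\to BU$ lifts to $\mathcal C$ up to homotopy.

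Lift the map classifying $[\xi]-n$. By compactness, the configurations lie in some $\mathbb C^m$ and their labels lie in some $\mathbb P^r$. Take small concentric closed balls $U_1\Subset U_2\Subset U_3$ about $*$. Let $\kappa$ be a self-map of $\mathbb P^r$ which is homotopic to the identity relative to $*$ and collapses $U_3$ to $*$.

Let $\widetilde K$ consist of the pairs $(p,z)$ such that $z$ is a point of the configuration at $p$ with label outside $U_1$. Let $C$ consist of those whose label is outside the interior of $U_2$. Let $\lambda$ be the label composed with $\kappa$. ∎

*2. The variety $\mathcal B$.* Fix an integer $d$ greater than twice the largest cardinality of a set $C_p$, and greater than $n$. Let $\mathcal S$ be the affine space of polynomial maps $F:\mathbb C^m\to\mathbb C^m$ with components
$$F_i=z_i^d+(\text{terms of total degree}<d).$$
The algebra $R_F=\mathbb C[z]/(F_1,\dots,F_m)$ has as a basis the monomials of degree less than $d$ in each variable. So these algebras form a trivial vector bundle $R$ of rank $d^m$ over $\mathcal S$. Put
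$$\mathcal A=\{(F,M):F\in\mathcal S,\ M\text{ an }r\times(r+1)\text{ matrix over }R_F\}\cong\mathbb C^N.$$

Let $\mathcal P$ be the set of pairs $(F,\ell)$, where $\ell\subset R_F^{r+1}$ is a direct summand which is free of rank one. It is open in the closed subscheme of $\mathcal S\times\mathrm{Gr}(d^m,(r+1)d^m)$ parametrizing submodules.

The space $\mathcal P$ is covered by charts indexed by nonzero $c\in\mathbb C^{r+1}$. In the chart given by $c$, the module $\ell$ has a unique generator $v$ with $\sum c_iv_i=1$. These charts are affine spaces and meet each other. So $\mathcal P$ is smooth, connected and quasi-projective.

The triples $(F,M,\ell)$ with $M\ell=0$ form the vector bundle $\operatorname{Hom}_R(R^{r+1}/\ell,R^r)$ over $\mathcal P$. Let $\mathcal B$ be the subset defined by the condition
$$\operatorname{rank}M(z)=r\quad\text{at every multiple zero }z\text{ of }F.$$
It is Zariski open, because the projection $\{(F,M,z):F(z)=0\}\to\mathcal A$ is finite. Thus $\mathcal B$ is a smooth connected quasi-projective variety.

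Let $\beta:\mathcal B\to\mathcal A$ forget $\ell$. Let $\mathcal H=\operatorname{Hom}_R(\ell,R)$, regarded as a vector bundle of rank $d^m$ on $\mathcal B$.

**LEMMA 5.2.** *(i) The map $\beta$ is an isomorphism over the complement of a subvariety $\mathcal Z\subset\mathcal A$ of codimension at least two.*

*(ii) The set of points of $\mathcal A$ over which the fibre of $\beta$ has dimension $k$ has codimension at least $2k$.*

*(iii) The bundle $T\mathcal B$ is stably isomorphic to $\mathcal H$ as a topological vector bundle.*

*Proof.* Let $\mathcal Z$ be the closed subvariety where $\operatorname{rank}M(z)<r$ at some zero $z$ of $F$. Off $\mathcal Z$ the map $M:R_F^{r+1}\to R_F^r$ is surjective, so $\ell=\ker M$, and $\beta$ is an isomorphism there.

For fixed $F$, evaluation of $M$ at distinct zeros of $F$ is a surjective linear map. The matrices of rank $r-k$ have codimension $k(k+1)$ among all $r\times(r+1)$ matrices. This proves (i).

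Consider a point in the image of $\beta$. The rank of $M$ drops only at simple zeros $z_1,\dots,z_s$ of $F$, say by $k_1,\dots,k_s$. The fibre is $\prod\mathbb P(\ker M(z_i))$, of dimension $\sum k_i$. For each fixed $F$ this situation occurs in codimension at least $\sum k_i(k_i+1)\ge2\sum k_i$. This proves (ii).

For (iii), we compute in topological K-theory:
$$\begin{aligned}[T\mathcal B]&=[T\mathcal S]+[\operatorname{Hom}_R(\ell,R^{r+1}/\ell)]+[\operatorname{Hom}_R(R^{r+1}/\ell,R^r)]\\ &=[T\mathcal S]+\bigl((r+1)[\mathcal H]-[R]\bigr)+\bigl(r(r+1)[R]-r[\mathcal H]\bigr).\end{aligned}$$
The bundles $T\mathcal S$ and $R$ are trivial. ∎

**LEMMA 5.3.** *There is a continuous map $\varphi:K\to\mathcal B$ such that $\varphi^*T\mathcal B$ is stably isomorphic to $\xi$.*

*Proof.* We first find $F_p\in\mathcal S$, continuous in $p\in K$, such that
$$F_p(z)=0,\qquad dF_p(z)=\mathrm{Id}\qquad(z\in C_p). \tag{5.2}$$
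Over a small neighbourhood of $p_0$, the set $C$ is contained in the sheets of $\widetilde K$ through the points of $C_{p_0}$. By the choice of $d$, Hermite interpolation along these sheets gives a continuous local solution. The conditions (5.2) are affine in $F_p$, so a partition of unity on $K$ gives a global solution.

The points of $C_p$ are simple zeros of $F_p$. Hence there is a decomposition of algebras
$$R_{F_p}=\bigoplus_{z\in C_p}\mathbb C\ \oplus\ R'_p .$$

Choose complex matrices $M(l)$, continuous in $l\in\mathbb P^r$, with $M(l)\,l=0$ and $\operatorname{rank}M(*)=r$. This amounts to choosing a section of a vector bundle with a prescribed value at one point.

Define $(M_p,\ell_p)$ summand by summand. On the summand indexed by $z\in C_p$ take $(M(\lambda(p,z)),\lambda(p,z))$. On $R'_p$ take the constant pair $(M(*),*)$, with scalars extended to $R'_p$. Every multiple zero of $F_p$ belongs to $R'_p$, so $\varphi(p)=(F_p,M_p,\ell_p)$ lies in $\mathcal B$.

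We check continuity at $p_0$. Each $z\in C_{p_0}$ continues to a simple zero $z'(p)$ of $F_p$, whose idempotent depends continuously on $p$. It also continues to a sheet $z(p)$ of $\widetilde K$. If $z(p)\in C_p$, then $z(p)=z'(p)$. Otherwise $\lambda(p,z(p))=*$ and $z'(p)\notin C_p$. In both cases the label assigned to $z'(p)$ is $\lambda(p,z(p))$, which is continuous. On the complementary summand the pair is constant. So $\varphi$ is continuous.

The fibre of $\varphi^*\mathcal H$ at $p$ is
$$\bigoplus_{z\in C_p}H_{\lambda(p,z)}\oplus R'_p.$$
Thus $\varphi^*\mathcal H=R^\lambda$. The lemma follows from (5.1) and Lemma 5.2(iii). ∎

*3. A generic linear section.* We use the Lefschetz theorem with large fibres [GM, Part II, §1.1], which says the following.

Let $\mathcal B$ be a smooth connected variety of dimension $N$, and let $\beta:\mathcal B\to\mathbb P^N$ be a morphism, not necessarily proper. Let $\phi(k)$ be the dimension of the set of points over which the fibre has dimension $k$. For a generic linear subspace $L$ of codimension $c$, the map $\pi_i(\beta^{-1}(L))\to\pi_i(\mathcal B)$ is bijective for $i<\hat n$ and surjective for $i=\hat n$, where
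$$\hat n=N-1-\sup_k\bigl(2k-N+\phi(k)+\min\{\phi(k),c-1\}\bigr).$$

*Proof of Theorem 2.1.* Let $L\subset\mathcal A$ be a generic affine subspace of dimension $n$, and put $Y^0=\beta^{-1}(L)$. By Bertini's theorem $Y^0$ is smooth of dimension $n$, with trivial normal bundle in $\mathcal B$. By Lemma 5.2(i), $Y^0\to L\cong\mathbb C^n$ is an isomorphism over the complement of $Z=\mathcal Z\cap L$, which has codimension at least two.

Lemma 5.2(ii) gives $\phi(k)\le N-2k$, and hence $\hat n\ge N-c=n$. So $Y^0$ is connected and the pair $(\mathcal B,Y^0)$ is $n$-connected.

Since $\dim K\le n$, the map $\varphi$ of Lemma 5.3 is homotopic to a map $\varphi':K\to Y^0$. The bundle $\varphi'^*TY^0$ is then stably isomorphic to $\xi$. Stably isomorphic complex bundles of rank $n$ over a complex of dimension less than $2n$ are isomorphic. Therefore $\varphi'^*TY^0\cong\xi$. ∎

## 6. Construction of étale maps

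**LEMMA 6.1.** *If $Z\subset\mathbb C^n$ is algebraic of codimension at least two, then $\mathbb C^n\setminus Z$ is covered.*

*Proof.* This is well known, and we recall the argument. Let the given point be $0\notin Z$. The cone over $Z$ with vertex $0$ has dimension at most $n-1$. So in generic linear coordinates, each projection $\pi_j$ forgetting $z_j$ is proper on $Z$ and satisfies $0\notin\pi_j(Z)$.

Choose a polynomial $p_j$, independent of $z_j$, which vanishes on $Z$ and has $p_j(0)=-\log2$. Multiplying the coordinate $z_j$ by $e^{p_j}$ is an automorphism which fixes $Z$ pointwise. The composition of these $n$ automorphisms fixes $0$ with differential $\frac12\mathrm{Id}$. Its basin of attraction misses $Z$ and is biholomorphic to $\mathbb C^n$ by [RR]. ∎

*Proof of Corollary 2.3.* The condition is clearly necessary. By Lemma 6.1 and Theorem 2.2, étale maps to $Y$ from compact convex sets in $\mathbb C^n$ are limits of entire étale maps. In particular, $Y$ has Property $S_n$ in the sense of [F2].

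For such $Y$, Theorem 2.1(a) of [F2] applies to every Stein manifold $X$ of dimension $n\ge\dim Y$. It says that a continuous map $X\to Y$ covered by a fibrewise surjective complex bundle map $TX\to TY$ is homotopic to a holomorphic submersion. In equal dimensions a submersion is étale. ∎

*Proof of Theorems I and II.* By Hironaka's theorem, $Y^0$ has a smooth projective compactification $Y_n$ on which $\beta$ extends to a morphism to $\mathbb P^n$. This morphism is birational, and Theorem II follows from Theorem 2.1(b).

Let $X$ be a Stein manifold of dimension $n$. By [AF] it has the homotopy type of a CW complex of dimension at most $n$. Theorem 2.1(b) gives a continuous map $f:X\to Y^0$ with $f^*TY^0\cong TX$. By Theorem 2.1(a), Corollary 2.3 applies to $Y^0$. Hence $f$ is homotopic to an étale map $X\to Y^0\subset Y_n$. ∎

*Proof of Corollary 2.4.* Let $f:X\to Y_n$ be étale, and fix a countable basis of coordinate balls in $Y_n$. Since $X$ is Stein, Baire's theorem gives $u\in\mathcal O(X)$ satisfying the following countably many conditions:

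- On each component of the manifold $\{(x,x'):x\ne x',\ f(x)=f(x')\}$, the function $u(x)-u(x')$ is not identically zero.
- If $\Omega$ is a basic ball and a component $W$ of $f^{-1}(\Omega)$ is not relatively compact in $X$, then $u$ is unbounded on $W$.

Send $x$ to the germ of $u\circ f^{-1}$ at $f(x)$, using the local inverse of $f$ through $x$. This map to the étalé space is locally biholomorphic, and it is injective by the first condition.

To see that its image is closed, take a germ in the closure and represent it by a bounded function $v$ on a basic ball $\Omega$. Then $u=v\circ f$ on some component $W$ of $f^{-1}(\Omega)$. By the second condition $W$ is relatively compact. So $f:W\to\Omega$ is proper and étale, hence surjective, and the germ lies in the image.

The image is open, closed and connected, so it is a component. ∎

*Proof of Corollary 2.5.* Cover $Y_n$ by finitely many Zariski open sets $U_i$ carrying étale morphisms $u_i:U_i\to\mathbb C^n$. If $f:X\to Y_n$ is étale, the injective restrictions of the maps $u_i\circ f$ form an atlas on $X$. The graphs of its transition maps lie in the Zariski closures of the sets $(u_i,u_j)(U_i\cap U_j)$. ∎
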